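# Lifting Sum-of-Squares Lower Bounds: Degree 2 to Linear Degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Basic semidefinite programs give the best known approximation algorithms for MaxCut and Max-$k$-Cut. The matching hardness results use reductions that raise the instance size to a large power. They leave open whether Sum-of-Squares (SoS) of degree $N^{0.1}$ on $N$-vertex graphs does better, as it does for Unique Games.

We lift two families of degree-2 integrality gaps to degree $\Omega(N)$, with arbitrarily small loss. This gives the following worst-case lower bounds for SoS of linear degree.

- It can report a cut of value $\frac12+\varepsilon$ when the optimum is $\frac12+(\frac12+o(1))\,\varepsilon/\ln(1/\varepsilon)$.
- It can fail to refute $k$-colorability when the maximum $k$-cut is $1-\frac1k+(2+o(1))\frac{\ln k}{k^2}$.
- Its integrality gap for independent set in graphs of maximum degree $\Delta$ is $\Omega(\Delta/\log^2\Delta)$.

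The first two bounds match the basic SDP, including the leading constants. The third matches known algorithms up to $\mathrm{poly}(\log\log\Delta)$. We also improve the linear-degree ratio for MaxCut from $16/17$ to $14/15$. Both MaxCut bounds extend to all SDP relaxations of size $\exp(o(N/\log^2N))$.

## 1 Introduction

The SoS hierarchy runs from basic semidefinite programming at degree 2 to brute force at linear degree. For graph problems such as MaxCut, a central question is where along this range the hierarchy first improves on its lowest level.

Mohanty, Raghavendra and Xu [MRX20] proposed to attack the question by *lifting* degree-2 lower bounds. They reached degree 4 on several random models. They also identified the obstacle in the worst case: the general technique for high-degree lower bounds needs a predicate that supports a pairwise uniform distribution, and a cut constraint does not.

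The recent proof of the Unique Games Conjecture [Ope26] shows that basic SDPs are optimal in polynomial time unless $\mathsf P=\mathsf{NP}$. This covers only the beginning of the hierarchy. The reductions raise the instance size to a power that grows as the errors shrink, so they can give at best degree $N^{c}$ for a small $c$. The loss is inherent to that route, because Unique Games has a subexponential algorithm [ABS15].

In this paper we show that, in three standard asymptotic regimes, the hierarchy makes essentially no progress before linear degree.

### 1.1 Our Results

Let $\Sigma$ be a finite alphabet. A function on $\Sigma^V$ has *degree at most $r$* if it is a sum of functions that each depend on at most $r$ coordinates.

**Definition 1.1.** A *degree-$r$ pseudoexpectation* on $\Sigma^V$ is a linear functional $\tilde{\mathbb E}$ on functions of degree at most $r$ such that $\tilde{\mathbb E}[1]=1$, and $\tilde{\mathbb E}[q^2]\ge0$ whenever $\deg q\le r/2$.

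We measure cuts as fractions of the edges. We write $\mathrm{SoS}_r(G)$ for the largest pseudoexpected cut value at degree $r$. We call $G$ *pseudo-$k$-colorable at degree $r$* if some degree-$r$ pseudoexpectation over colorings $c\in[k]^{V(G)}$ has $\tilde{\mathbb E}\,\mathbf 1[c(v)=c(w)]=0$ on every edge $vw$.

The objects we lift are weighted graphs on a product space. Let $\Omega=\Omega_n=\{\pm1,\dots,\pm n\}$ be the set of *literals*, with the uniform measure. For $f:\Omega^m\to\mathbb R$ put
$$f_j(\ell)=\mathbb E[f(u)\mid u_j=\ell],\qquad \bar f=\frac1m\sum_{j=1}^m f_j .$$
The *cut template* and the *coloring template* are the weighted graphs with quadratic forms
$$\mathcal B^{\rm cut}_{m,\lambda}(f)=\frac{\mathbb E_\ell[\bar f(\ell)\bar f(-\ell)]+\lambda\,\mathbb E f^2}{1+\lambda},\qquad 
\mathcal B^{\rm col}_{m}(f)=\frac1m\sum_{j=1}^m\mathbb E_\ell[f_j(\ell)f_j(-\ell)].$$
In both, two tuples are joined when they contain opposite literals. The coloring template requires these literals to be in the same position. The cut template also has loops of relative weight $\lambda$.

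Both templates have a simple degree-2 solution. Send $u$ to $m^{-1/2}\sum_j\mathrm{sgn}(u_j)e_{|u_j|}$. Almost every non-loop edge then has inner product $-1/m$. This corresponds to cut value $\frac12+\frac{1/m-\lambda}{2(1+\lambda)}$, and to a vector $(m+1)$-coloring. Our main theorem attains the same values at linear degree without creating better integral solutions.

**Theorem 1.2 (Main theorem).** Let $\mathcal B$ be one of the following:

- $\mathcal B^{\rm cut}_{m,\lambda}$, where $m\ge4$ is a perfect square and $\lambda\ge0$;
- $\mathcal B^{\rm col}_m$, where $m+1\ge4$ is the order of a Hadamard matrix.

For every $\eta>0$ there are $K,\delta>0$ such that, for all large $n$, some simple unweighted graph $G$ on $N=Kn$ vertices has the following properties.

1. *(Soundness.)* Let $I$ be $[-1,1]$ or $[0,1]$, and let $g$ map $V(G)$ to the endpoints of $I$. Then there is $f:\Omega_n^m\to I$ with
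$$|\mathbb Ef-\mathbb Eg|\le\eta\qquad\text{and}\qquad \mathbb E_{vw\in E(G)}[g(v)g(w)]\ge\mathcal B(f)-\eta .$$
2. *(Completeness.)* For the cut template, $\mathrm{SoS}_{\delta N}(G)\ge\frac12+\frac{1/m-\lambda}{2(1+\lambda)}-\eta$. For the coloring template, $G$ is pseudo-$(m+1)$-colorable at degree $\delta N$.

In the applications below, "at linear degree" means at degree $\delta N$ on graphs with $N\to\infty$ vertices. The constant $\delta>0$ depends only on the parameters in the statement.

**MaxCut.** Charikar and Wirth [CW04] round a degree-2 solution of value $\frac12+\varepsilon$ to a cut of value $\frac12+\Omega(\varepsilon/\log(1/\varepsilon))$. O'Donnell and Wu [OW08] showed that the precise degree-2 guarantee is $\frac12+(\frac12+o(1))\,\varepsilon/\ln(1/\varepsilon)$. We show that linear degree has the same guarantee.

**Theorem 1.3.** For every small enough $\varepsilon>0$, there are graphs with SoS value at least $\frac12+\varepsilon$ at linear degree and maximum cut at most
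$$\frac12+\frac{\varepsilon}{2\ln(1/\varepsilon)-27\ln\ln(1/\varepsilon)} .$$

The smallest cut template already improves the known ratio at linear degree.

**Theorem 1.4.** For every $\eta>0$, there are graphs with SoS value at least $\frac58-\eta$ at linear degree and maximum cut at most $\frac7{12}+\eta$. The limiting ratio is $14/15$.

A theorem of Kothari and Lin [KL26] carries these gaps over to arbitrary SDP relaxations in the sense of [LRS15].

**Corollary 1.5.** Let $c$ and $s$ be the SoS bound and the maximum cut bound in Theorem 1.3 or 1.4, and let $s<c'<c$. An SDP relaxation of MaxCut on $N$ vertices that has value at most $c'$ on all graphs with maximum cut at most $s$ must have size $\exp(\Omega(N/\log^2N))$.

**Max-$k$-Cut.** The algorithm of Frieze and Jerrum [FJ97] has approximation ratio $1-\frac1k+(2+o(1))\frac{\ln k}{k^2}$. We match it at linear degree, with perfect completeness.

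**Theorem 1.6.** Let $k\ge4$, and let $h\le k$ be the largest order of a Hadamard matrix, so that $h=(1-o(1))k$. For every $\eta>0$, there are graphs that are pseudo-$k$-colorable at linear degree and have maximum $k$-cut at most
$$1-\frac1k+\frac{2\ln k}{k(h-1)}+\eta .$$

**Independent set in bounded-degree graphs.** For fixed maximum degree $\Delta$, there is a polynomial-time algorithm with ratio $(\Delta/\log^2\Delta)\cdot\mathrm{poly}(\log\log\Delta)$ [BGG18].

**Theorem 1.7.** For every large $\Delta$, there are $N$-vertex graphs of maximum degree at most $\Delta$ whose independence number is at most $34N\ln\Delta/\Delta$, and whose SoS independent set value at linear degree is at least $N/(9\ln\Delta)$.

**What remains open.** Our tight bounds are asymptotic in $\varepsilon$, $k$ and $\Delta$. We do not reach the Goemans–Williamson ratio $0.878$ at linear degree, and we do not know whether a subexponential algorithm can beat it.

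### 1.2 Related Work

The lift of [MRX20] applies to degree-2 solutions with small off-diagonal entries. It keeps the instance fixed and produces degree 4. Their Sherrington–Kirkpatrick bound was later extended to degree $N^{\Omega(1)}$ [GJJPR20]. Our lift also concerns weakly correlated vectors, but it changes the instance, which a worst-case lower bound is free to do.

Linear-degree lower bounds begin with Grigoriev [Gri01] and Schoenebeck [Sch08]. They were extended to pairwise uniform predicates in [Tul09, Cha16, BCK15, KMOW17]. The result of [KMOW17] is the only SoS lower bound that we use.

For our problems, the best linear-degree gaps we know of are the following.

- For MaxCut, the ratio $16/17$ follows from [Sch08] and the gadgets of [TSSW00].
- For Max-$k$-Cut, gadget reductions such as that of [GS13] lose a constant factor already in the $1/k$ term.
- For independent set, Chan's construction [Cha16] gives $\Delta/\log^4\Delta$.

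Thresholds of the orders in Theorems 1.3, 1.6 and 1.7 were first shown to be hard under the Unique Games Conjecture [KO09, OW08, KKMO07, AKS11]. Bhangale and Khot [BK19] proved NP-hardness for the first and third up to constant factors.

Several of our ingredients have precedents. Reductions that exploit the pseudorandomness of a random CSP go back to Feige [Fei02]; see also [BKS13]. Joining constraints that conflict on a variable is the idea of [FGLSS96]. The use of loops to penalize the nonlinear part of a cut follows Khot and O'Donnell [KO09]. The analytic tools are credited where they appear.

### 1.3 Technical overview

**Sampling the template.** A template has $(2n)^m$ vertices. Apart from loops, its edges see a function only through its $m$ marginals, which consist of $O(n)$ numbers. A duality argument shows that a sample of $O(n)$ vertices admits essentially no new marginals. So the sample has no better integral solutions than the template.

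**Making the vectors Boolean.** Read each sampled tuple as a constraint on $n$ hidden bits, saying that its $m$ literals sum to $\pm\sqrt m$. If all these constraints hold, pairing the degree-2 vectors with the hidden bits gives a genuine cut with the degree-2 value.

The constraint is pairwise uniform, precisely because the vectors have unit length. So although the edges are not pairwise uniform constraints, the *vertices* are. SoS therefore believes in this cut up to degree $\Omega(n)$, which is linear in the sample size. For coloring, the constraint instead says that the literals spell a row of a Hadamard matrix.

**Sharp constants.** It remains to bound the integral optimum of each template. The marginals may have heavy tails, so a central limit theorem does not apply. We use two exact inequalities instead: a convex comparison with Rademacher sums for MaxCut, and a two-variable entropy inequality for coloring. Both give the Gaussian constant.

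## 2 Lifts of a degree-2 solution

Both templates have the form
$$\mathcal B(f)=\frac1{1+\lambda}\Big(\sum_{j,j'}p(j,j')\,\mathbb E_\ell[f_j(\ell)f_{j'}(-\ell)]+\lambda\,\mathbb Ef^2\Big).\tag{1}$$
For the cut template, $p$ is uniform on $[m]^2$. For the coloring template, $p$ is uniform on the diagonal and $\lambda=0$.

**Observation 2.1.** Let $\tilde{\mathbb E}$ have degree $r$.

- A nonnegative function of at most $r/2$ coordinates is a square, so its pseudoexpectation is nonnegative.
- Pushing $\tilde{\mathbb E}$ forward along a map whose output coordinates each depend on at most $m$ inputs gives a pseudoexpectation of degree $\lfloor r/m\rfloor$.

Call $\mathcal C\subsetneq\{\pm1\}^m$ *pairwise uniform* if any two coordinates of a uniformly random element of $\mathcal C$ are independent unbiased bits. We attach such a set to each template.

- *Cut template.* Take $\mathcal C=\{z:\sum_jz_j=\pm\sqrt m\}$. It is nonempty, and it is invariant under negation and under permutations of coordinates. Since $\mathbb E(\sum_j z_j)^2=m$, all pairwise correlations vanish.
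- *Coloring template.* Take a Hadamard matrix of order $m+1$ whose first column is all ones, and delete that column. Let $\mathcal C$ consist of the $m+1$ rows.

For $x\in\{\pm1\}^n$, write $x(\ell)=\mathrm{sgn}(\ell)x_{|\ell|}$ and $x(u)=(x(u_1),\dots,x(u_m))$. Let $D\ge2$ be a large integer. Draw $u^1,\dots,u^{Dn}\in\Omega^m$ independently and uniformly from the tuples with $m$ distinct variables. Put $\mathrm{viol}_t(x)=\mathbf 1[x(u^t)\notin\mathcal C]$.

**Fact 2.2 ([KMOW17], at constant density).** For every pairwise uniform $\mathcal C$ and every $D$, there is $\delta_0>0$ with the following property. For all large $n$, with probability at least $0.9$, some degree-$\delta_0n$ pseudoexpectation on $\{\pm1\}^n$ has $\tilde{\mathbb E}[\mathrm{viol}_t]=0$ for all $t$.

For the coloring template, the *sample* is this list of tuples. For the cut template, we also append the tuples $-u^1,\dots,-u^{Dn}$. This adds no new constraints, because $\mathcal C=-\mathcal C$. In both cases we write the sample as $u^1,\dots,u^M$.

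For $y:[M]\to\mathbb R$, define the empirical marginals
$$y_j(\ell)=\frac{2n}M\sum_{t:\,u^t_j=\ell}y(t).$$
For every $\varphi:\Omega\to\mathbb R$, they satisfy
$$\mathbb E_\ell[\varphi(\ell)\,y_j(\ell)]=\mathbb E_t[\varphi(u^t_j)\,y(t)].\tag{2}$$
Define $\mathcal B(y)$ by formula (1). Then $\mathcal B(y)=\sum_{t,t'}W(t,t')\,y(t)y(t')$, where
$$W(t,t')=\frac1{1+\lambda}\Big(\frac{2n}{M^2}\sum_{j,j'}p(j,j')\,\mathbf 1[u^t_j=-u^{t'}_{j'}]+\frac\lambda M\mathbf 1[t=t']\Big).$$
The matrix $W$ is symmetric. Since $M\ge2n$, its entries lie in $[0,1/M]$.

**Lemma 2.3.** Suppose the conclusion of Fact 2.2 holds and $n$ is large. There is a pseudoexpectation of degree $\lfloor\delta_0n/m\rfloor$ with the following property.

1. For the cut template, it is over $y\in\{\pm1\}^M$, and $\tilde{\mathbb E}\,\mathcal B(y)\le\frac{\lambda-1/m}{1+\lambda}$.
2. For the coloring template, it is over $c\in\mathcal C^M$, and $\tilde{\mathbb E}\,\mathbf 1[c(t)=c(t')]=0$ whenever $W(t,t')>0$.

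*Proof.* In each case we push forward the pseudoexpectation of Fact 2.2.

(1) Let $S_t=\sum_jx(u^t_j)$. For $t\le Dn$, let $y(t)=\mathrm{sgn}(S_t)$, with $\mathrm{sgn}(0)=1$. Give each appended tuple the opposite value. Then $y(t)S_t=|S_t|$ for every $t$, and $\bar y=\frac1m\sum_jy_j$ is an odd function on $\Omega$. Hence
$$(1+\lambda)\,\mathcal B(y)=\lambda-\mathbb E_\ell\,\bar y(\ell)^2 .$$

We have $\big||S_t|-\sqrt m\big|\le m\cdot\mathrm{viol}_t$ pointwise. So $\tilde{\mathbb E}|S_t|=\sqrt m$ by Observation 2.1. By (2),
$$\tilde{\mathbb E}\,\mathbb E_\ell[\bar y(\ell)x(\ell)]=\frac1m\,\mathbb E_t\,\tilde{\mathbb E}|S_t|=\frac1{\sqrt m}.$$
Each $\bar y(\ell)$ has degree at most $m$ in $x$, so positivity gives
$$0\le\tilde{\mathbb E}\,\mathbb E_\ell\Big(\bar y(\ell)-\frac{x(\ell)}{\sqrt m}\Big)^2=\tilde{\mathbb E}\,\mathbb E_\ell\,\bar y(\ell)^2-\frac1m .$$

(2) Let $c(t)=x(u^t)$ if this lies in $\mathcal C$, and let $c(t)$ be a fixed element of $\mathcal C$ otherwise. If $W(t,t')>0$, then $u^t_j=-u^{t'}_j$ for some $j$, so $x(u^t)\ne x(u^{t'})$. Thus
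$$0\le\mathbf 1[c(t)=c(t')]\le\mathrm{viol}_t+\mathrm{viol}_{t'}$$
as functions of at most $2m$ bits. Now apply Observation 2.1. ∎

## 3 Soundness of the Lift

Fix a small $\zeta>0$. All norms are taken with respect to uniform probability measures. Let $d_j$ be the $j$-th empirical marginal of the constant function $1$.

### 3.1 Good samples

A *test* is a function of the form
$$\Psi(u)=\min_{a\in I}\Big(a\sum_{j}\varphi_j(u_j)+\beta a^2\Big),$$
where $\varphi_1,\dots,\varphi_m:\Omega\to[-1,1]$, $\beta\in[0,1]$, and $I$ is $[-1,1]$ or $[0,1]$. Every test takes values in $[-m,0]$. Call the sample *good* if

- (a) $|\mathbb E_t\Psi(u^t)-\mathbb E_{u\in\Omega^m}\Psi(u)|\le\zeta^2$ for every test $\Psi$, and
- (b) $\|d_j-1\|_2\le\zeta$ for every $j$.

**Lemma 3.1.** If $D\ge D_0(m,\zeta)$ and $n$ is large, the sample is good with probability at least $0.8$.

*Proof.* First consider the $Dn$ independent tuples.

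Round $\beta$ and the values of the $\varphi_j$ to a grid of mesh $\zeta^2/(4m+4)$. This changes $\Psi$ by at most $\zeta^2/4$ pointwise. It leaves at most $e^{Cn}$ tests, where $C=C(m,\zeta)$.

By Hoeffding's inequality, the empirical mean of a fixed test deviates from its expectation by more than $\zeta^2/4$ with probability at most $2\exp(-\zeta^4Dn/8m^2)$. Requiring distinct variables changes that expectation by at most $m^3/n$. For large $D$, a union bound gives (a) with probability $1-o(1)$.

Each $d_j(\ell)$ is distributed as $\frac2D\,\mathrm{Bin}(Dn,\frac1{2n})$. It has mean $1$ and variance at most $2/D$. By Markov's inequality, (b) fails with probability at most $2m/(D\zeta^2)$.

Finally, (a) and (b) are preserved by negating all tuples, and by concatenating two samples of equal length. This covers the cut template. ∎

### 3.2 Extending a function from the sample

**Lemma 3.2.** Suppose the sample is good, and let $I$ be $[-1,1]$ or $[0,1]$. For every $y:[M]\to I$, there is $f:\Omega^m\to I$ with
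$$|\mathbb Ef-\mathbb Ey|\le\zeta^2\qquad\text{and}\qquad\mathcal B(y)\ge\mathcal B(f)-9\zeta .$$
Moreover, $\big|\sum_{t,t'}W(t,t')-1\big|\le3\zeta$.

*Proof.* For $f:\Omega^m\to I$ and $(\varphi,\beta)$ as in the definition of a test, let
$$J(f;\varphi,\beta)=\sum_j\mathbb E_\ell\big[\varphi_j\,(f_j-y_j)\big]+\beta\,(\mathbb Ef^2-\mathbb Ey^2).$$
Given $(\varphi,\beta)$, let $f(u)$ be a minimizer in the definition of $\Psi(u)$. The terms involving $f$ then add up to $\mathbb E_u\Psi(u)$. By (2), the subtracted terms add up to at least $\mathbb E_t\Psi(u^t)$. Hence $\min_fJ\le\zeta^2$ by (a).

The function $J$ is convex in $f$ and linear in $(\varphi,\beta)$, and both arguments range over compact convex sets. By the minimax theorem, a single $f$ works for all $(\varphi,\beta)$. That is,
$$\sum_j\|f_j-y_j\|_1+(\mathbb Ef^2-\mathbb Ey^2)_+\le\zeta^2 .\tag{3}$$
In particular, $|\mathbb Ef-\mathbb Ey|\le\|f_1-y_1\|_1\le\zeta^2$.

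Let $y'_j$ be $y_j$ truncated to $[-1,1]$. Since $|y_j|\le d_j$, property (b) gives $\|y_j-y'_j\|_2\le\zeta$ and $\|y_j\|_2\le2$. Since $|f_j|\le1$,
$$\|y'_j-f_j\|_2^2\le2\|y_j-f_j\|_1\le2\zeta^2 .$$
So $\|y_j-f_j\|_2\le3\zeta$. By Cauchy–Schwarz, each term $\mathbb E_\ell[y_j(\ell)y_{j'}(-\ell)]$ is within $9\zeta$ of the corresponding term for $f$. Together with (3), this gives $\mathcal B(y)\ge\mathcal B(f)-9\zeta$.

The last claim follows from $|\mathbb E_\ell[d_j(\ell)d_{j'}(-\ell)]-1|\le3\zeta$. ∎

### 3.3 Wrap-up

*Proof of Theorem 1.2.* Fix a good sample that satisfies the conclusion of Fact 2.2, and fix the pseudoexpectation of Lemma 2.3.

Let $T=\lceil20/\zeta^2\rceil$ and $V(G)=[M]\times[T]$. Join distinct vertices $(t,a)$ and $(t',a')$ independently with probability $M\cdot W(t,t')$.

Consider a symmetric function $Y:V(G)^2\to[-1,1]$, and let $\hat Y(t,t')$ be its average over $a,a'\in[T]$. We claim that
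$$\Big|\frac2{T^2M}\sum_{vw\in E(G)}Y(v,w)-\sum_{t,t'}W(t,t')\,\hat Y(t,t')\Big|\le2\zeta,\tag{4}$$
except with probability $2\exp(-\zeta^2T^2M/10)\le2e^{-2TM}$. Indeed, the expectation of the first term differs from the second by at most $1/T$, which accounts for the pairs $v=w$. The sum over edges has variance at most $T^2M$, so Bernstein's inequality gives the claim.

By a union bound, there is a graph $G$ for which (4) holds for all of the following functions at once:

- $Y(v,w)=g(v)g(w)$, for each of the at most $2\cdot2^{TM}$ functions $g$ with values in $\{\pm1\}$ or in $\{0,1\}$;
- for the cut template, $Y((t,a),(t',a'))=\tilde{\mathbb E}[y(t)y(t')]$.

Taking $g\equiv1$ shows that $2|E(G)|/(T^2M)$ is within $5\zeta$ of $1$. So for each of these functions $Y$, its average over the edges is $\sum W\hat Y\pm O(\zeta)$.

For soundness, put $y(t)=\mathbb E_a\,g(t,a)\in I$. Then $\sum W\hat Y=\mathcal B(y)$, and Lemma 3.2 supplies $f$.

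For completeness, give $(t,a)$ the value or color of $t$. For the cut template, the pseudoexpected cut is $\frac12(1-\tilde{\mathbb E}\,\mathcal B(y))\pm O(\zeta)$. For the coloring template, every edge lies over a pair with $W(t,t')>0$. Lemma 2.3 gives the conclusion in both cases. Its degree $\lfloor\delta_0n/m\rfloor$ is linear in $N=TM$.

Choosing $\zeta$ to be a small multiple of $\eta$ completes the proof. ∎

## 4 Linear-Degree SoS Lower Bounds for MaxCut

### 4.1 The linear part of a cut

Fix $f:\Omega^m\to[-1,1]$. Write $\bar f=e+o$, with $e$ even and $o$ odd, and define
$$L(u)=\sum_{j=1}^mo(u_j),\qquad\sigma^2=\mathbb EL^2=m\|o\|_2^2 .$$
Then $L$ is a sum of $m$ i.i.d. symmetric random variables, and $|L|\le m$. Also,
$$\mathbb E[fL]=m\,\mathbb E[\bar f\,o]=\sigma^2 .\tag{5}$$
It follows that $\sigma\le1$ and $\mathbb Ef^2=\sigma^2+\mathbb E(f-L)^2$. Finally,
$$-\mathbb E_\ell[\bar f(\ell)\bar f(-\ell)]=\|o\|_2^2-\|e\|_2^2\le\frac{\sigma^2}m .\tag{6}$$

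### 4.2 Sums of symmetric random variables

We first show that $L$ must leave $[-1,1]$ roughly as often as a Rademacher sum of the same variance. This is a case of a classical comparison (see [FHJSZ97]), and we include the proof.

**Lemma 4.1.** Let $R$ be a sum of $m$ independent uniform signs. Then
$$\mathbb E(|L|-1)_+^3\ \ge\ \mathbb E\big(\sigma|R|/\sqrt m-1\big)_+^3 .$$

*Proof.* The function $\Phi(z)=(|z|-1)_+^3$ has a convex second derivative. Fix $a$, and let $G_a(v)=\frac12\big(\Phi(a+\sqrt v)+\Phi(a-\sqrt v)\big)$. Then
$$G_a'(v)=\frac14\int_0^1\big(\Phi''(a+r\sqrt v)+\Phi''(a-r\sqrt v)\big)\,dr$$
is nondecreasing in $v$, so $G_a$ is convex.

For a symmetric random variable $X$, Jensen's inequality gives $\mathbb E\,\Phi(a+X)=\mathbb E\,G_a(X^2)\ge G_a(\mathbb EX^2)$. So replacing a summand of $L$ by $\pm\sigma/\sqrt m$ does not increase $\mathbb E\,\Phi(L)$. Replace the summands one at a time. ∎

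**Lemma 4.2.** Let $\varepsilon$ be small enough, and set
$$\Lambda=\ln(1/\varepsilon),\qquad m=\lceil\Lambda\rceil^2,\qquad\gamma=2(m+2)\varepsilon,\qquad\tau^2=2\Lambda-26\ln\Lambda .$$
Then every $f:\Omega^m\to[-1,1]$ satisfies $\sigma^2-(1-\gamma)\,\mathbb Ef^2\le\gamma/\tau^2$.

*Proof.* The left side equals $\gamma\sigma^2-(1-\gamma)\,\mathbb E(f-L)^2$. This settles the case $\sigma\le1/\tau$. For $\sigma>1/\tau$, it suffices to show that $\mathbb E(f-L)^2\ge2\gamma$, since $\sigma\le1$ and $\gamma\le\frac12$.

Let $b$ be the least integer that is at least $\tau\sqrt m+1$ and has the parity of $m$. Then $b\le\tau\sqrt m+3\le m$. Put $\theta=b/m$. The standard lower bound on binomial coefficients gives
$$\Pr[R=b]\ge\frac1{m+1}\exp\Big(-m\sum_{i\ge1}\frac{\theta^{2i}}{2i(2i-1)}\Big)\ge\frac1{m+1}\exp\Big(-\frac{b^2}{2m}-\frac{b^4}{m^3}\Big).$$
For large $\Lambda$ we have $b^2/m\le\tau^2+2\le2\Lambda$, and hence $b^4/m^3\le4$. Therefore
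$$\Pr[R=b]\ge\frac{e^{-\tau^2/2-5}}{m+1}=\frac{e^{-5}\,\varepsilon\Lambda^{13}}{m+1}.$$

When $R=b$, we have $\sigma|R|/\sqrt m-1\ge1/(\tau\sqrt m)\ge1/m$. Using $|f|\le1$, then $|L|\le m$, and then Lemma 4.1,
$$\mathbb E(f-L)^2\ \ge\ \mathbb E(|L|-1)_+^2\ \ge\ \frac1m\,\mathbb E(|L|-1)_+^3\ \ge\ \frac{e^{-5}\,\varepsilon\Lambda^{13}}{m^4(m+1)} .$$
The right side is $\Omega(\varepsilon\Lambda^3)$, while $2\gamma=O(\varepsilon\Lambda^2)$. ∎

For $m=4$ we use Glasser's bound on the mean difference [Gla62].

**Lemma 4.3.** If $m=4$, then $\sigma^2\le2/3$.

*Proof.* By symmetry, $L$ is distributed as $Y-Y'$, where $Y,Y'$ are independent copies of $o(u_1)+o(u_2)$. Let $q$ be the quantile function of $Y$. By Cauchy–Schwarz,
$$\mathbb E|Y-Y'|=2\int_0^1(2r-1)\,q(r)\,dr\le\frac2{\sqrt3}\,\|Y\|_2=\sqrt{2/3}\;\sigma .$$
By (5), $\sigma^2\le\mathbb E|L|$, and the claim follows. ∎

### 4.3 Wrap-up

A cut $g:V(G)\to\{\pm1\}$ has value $\frac12\big(1-\mathbb E_{vw}[g(v)g(w)]\big)$. So the graphs of Theorem 1.2 have maximum cut at most $\frac12+\frac12\sup_f(-\mathcal B(f))+\eta$.

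*Proof of Theorem 1.3.* Take the parameters of Lemma 4.2 and $\lambda=(1-\gamma)/m$. Then $m(1+\lambda)=m+1-\gamma$. Put
$$\varepsilon'=\frac{1/m-\lambda}{2(1+\lambda)}=\frac{m+2}{m+1-\gamma}\,\varepsilon ,$$
so that $\varepsilon<\varepsilon'\le(1+2/m)\,\varepsilon$.

By Theorem 1.2, the SoS value is at least $\frac12+\varepsilon'-\eta$. By (6) and Lemma 4.2,
$$-\frac12\,\mathcal B(f)\le\frac{\sigma^2-(1-\gamma)\,\mathbb Ef^2}{2m(1+\lambda)}\le\frac{\varepsilon'}{\tau^2}<\frac{\varepsilon}{2\Lambda-27\ln\Lambda}.$$
Both comparisons with the claimed bounds are strict and do not depend on $n$. The theorem follows by taking $\eta$ small. ∎

*Proof of Theorem 1.4.* Take $m=4$ and $\lambda=0$. The SoS value is at least $\frac12+\frac18-\eta$. By (6) and Lemma 4.3, $-\mathcal B(f)\le\frac16$. So the maximum cut is at most $\frac12+\frac1{12}+\eta$. ∎

## 5 Linear-Degree SoS Lower Bounds for Max-$k$-Cut and Independent Set

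### 5.1 Edges inside a small set

Let $\psi(a)=a\ln a-a+1$ for $a\ge0$.

**Lemma 5.1.** For all $a,b\ge0$, we have $(a-1)(b-1)\ge-\psi(a)-\psi(b)$.

*Proof.* Young's inequality gives $\psi(a)\ge ra-e^r+1$ for every real $r$. With $r=1-b$, this becomes
$$\psi(a)+(a-1)(b-1)\ge-(e^{1-b}+b-2).$$
It remains to check that $\psi(b)\ge e^{1-b}+b-2$. Both sides vanish at $b=1$, as do their first derivatives. Their second derivatives satisfy $1/b\ge e^{1-b}$. ∎

Define $\Theta(\mu)=\mu^2\big(1-\frac2m\ln\frac1\mu\big)$, with $\Theta(0)=0$. The next proof follows the entropy method for the level-1 inequality [IMR14].

**Lemma 5.2.** Every $f:\Omega^m\to[0,1]$ satisfies $\mathcal B^{\rm col}_m(f)\ge\Theta(\mathbb Ef)$.

*Proof.* We may assume $\mu=\mathbb Ef>0$. The density $f/\mu$ is at most $1/\mu$, so its relative entropy with respect to the uniform measure is at most $\ln(1/\mu)$. Relative entropy with respect to a product measure is at least the sum of the relative entropies of the marginals. With $a_j=f_j/\mu$, this says
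$$\sum_j\mathbb E_\ell\,\psi(a_j(\ell))\le\ln(1/\mu).$$
Since $\mathbb Ea_j=1$, Lemma 5.1 gives
$$\mathbb E_\ell[a_j(\ell)a_j(-\ell)]=1+\mathbb E_\ell\big[(a_j(\ell)-1)(a_j(-\ell)-1)\big]\ge1-2\,\mathbb E_\ell\,\psi(a_j(\ell)).$$
Average over $j$ and multiply by $\mu^2$. ∎

The function $\Theta$ is uniformly continuous on $[0,1]$. So Theorem 1.2 and Lemma 5.2 give the following.

**Corollary 5.3.** Let $m+1\ge4$ be a Hadamard order, and let $\eta>0$. There are graphs that are pseudo-$(m+1)$-colorable at linear degree, in which every set of $\mu N$ vertices contains at least a $\Theta(\mu)-\eta$ fraction of the edges.

### 5.2 Max-$k$-Cut wrap-up

*Proof of Theorem 1.6.* Paley's construction gives a Hadamard matrix of order $q+1$ for every prime $q\equiv3\pmod4$. By the prime number theorem in arithmetic progressions, $h=(1-o(1))k$.

Put $m=h-1$. We may assume $2\ln k\le m$, since otherwise the claimed bound exceeds $1$. Take the graphs of Corollary 5.3 with error $\eta/k$. They are pseudo-$h$-colorable, and hence pseudo-$k$-colorable.

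Consider a $k$-coloring whose nonempty classes have densities $\mu_i$. Let $Q=\sum_i\mu_i^2\ge1/k$. By concavity of the logarithm,
$$\sum_i\frac{\mu_i^2}Q\ln\frac1{\mu_i}\le\ln\frac{\sum_i\mu_i}Q=\ln\frac1Q\le\ln k .$$
So the fraction of monochromatic edges is at least
$$\sum_i\Theta(\mu_i)-\eta\ \ge\ Q\Big(1-\frac{2\ln k}m\Big)-\eta\ \ge\ \frac1k-\frac{2\ln k}{km}-\eta .\qquad∎$$

### 5.3 Independent set wrap-up

The degree-$r$ relaxation maximizes $\tilde{\mathbb E}\sum_vz_v$ over pseudoexpectations on $\{0,1\}^V$. It requires $\tilde{\mathbb E}[z_vz_w\,q]=0$ for every edge $vw$ and every $q$ of degree at most $r-2$.

*Proof of Theorem 1.7.* Let $m+1$ be the least power of two with $m\ge4\ln\Delta$. For large $\Delta$, we have $m+1\le9\ln\Delta$.

Take a graph from Corollary 5.3 with $\eta=1/(4\Delta^2)$, and let $N_0$ be its number of vertices. Every set of density $\mu\ge1/\Delta$ contains at least a $\mu^2/2-\eta\ge\mu^2/4$ fraction of its edges.

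Keep only $\lfloor\Delta N_0/4\rfloor$ edges, drawn independently and uniformly. Let $\mu N_0=\lceil17N_0\ln\Delta/\Delta\rceil$. The expected number of independent sets of this size is at most
$$(e/\mu)^{\mu N_0}\exp\big(1-\mu^2\Delta N_0/16\big)\le\exp\big(1-\mu N_0\ln\Delta/16\big)<1 .$$
Fix an outcome with no such set.

The average degree is at most $\Delta/2$. Deleting all vertices of degree greater than $\Delta$ therefore leaves $N\ge N_0/2$ vertices. The remaining graph has independence number at most $34N\ln\Delta/\Delta$.

This subgraph is still pseudo-$(m+1)$-colorable at degree $\delta N_0$. For some color $i$, the variables $z_v=\mathbf 1[c(v)=i]$ satisfy $\tilde{\mathbb E}\sum_vz_v\ge N/(m+1)$. On every edge, $\tilde{\mathbb E}[(z_vz_w)^2]=0$. By Cauchy–Schwarz, $\tilde{\mathbb E}[z_vz_w\,q]=0$ whenever $\deg q\le\delta N_0/2$. So the solution is feasible at degree $\delta N_0/2$. ∎

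## References

- [ABS15] S. Arora, B. Barak, D. Steurer. Subexponential algorithms for unique games and related problems. *J. ACM*, 2015.
- [AKS11] P. Austrin, S. Khot, M. Safra. Inapproximability of vertex cover and independent set in bounded degree graphs. *Theory of Computing*, 2011.
- [BCK15] B. Barak, S. O. Chan, P. Kothari. Sum of squares lower bounds from pairwise independence. STOC 2015.
- [BGG18] N. Bansal, A. Gupta, G. Guruganesh. On the Lovász theta function for independent sets in sparse graphs. *SIAM J. Comput.*, 2018.
- [BK19] A. Bhangale, S. Khot. UG-hardness to NP-hardness by losing half. CCC 2019.
- [BKS13] B. Barak, G. Kindler, D. Steurer. On the optimality of semidefinite relaxations for average-case and generalized constraint satisfaction. ITCS 2013.
- [Cha16] S. O. Chan. Approximation resistance from pairwise-independent subgroups. *J. ACM*, 2016.
- [CW04] M. Charikar, A. Wirth. Maximizing quadratic programs: extending Grothendieck's inequality. FOCS 2004.
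- [Fei02] U. Feige. Relations between average case complexity and approximation complexity. STOC 2002.
- [FGLSS96] U. Feige, S. Goldwasser, L. Lovász, S. Safra, M. Szegedy. Interactive proofs and the hardness of approximating cliques. *J. ACM*, 1996.
- [FHJSZ97] T. Figiel, P. Hitczenko, W. Johnson, G. Schechtman, J. Zinn. Extremal properties of Rademacher functions with applications to the Khintchine and Rosenthal inequalities. *Trans. AMS*, 1997.
- [FJ97] A. Frieze, M. Jerrum. Improved approximation algorithms for MAX $k$-CUT and MAX BISECTION. *Algorithmica*, 1997.
- [GJJPR20] M. Ghosh, F. G. Jeronimo, C. Jones, A. Potechin, G. Rajendran. Sum-of-squares lower bounds for Sherrington–Kirkpatrick via planted affine planes. FOCS 2020.
- [Gla62] G. Glasser. Variance formulas for the mean difference and coefficient of concentration. *JASA*, 1962.
- [Gri01] D. Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. *Theoret. Comput. Sci.*, 2001.
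- [GS13] V. Guruswami, A. K. Sinop. Improved inapproximability results for maximum $k$-colorable subgraph. *Theory of Computing*, 2013.
- [IMR14] R. Impagliazzo, C. Moore, A. Russell. An entropic proof of Chang's inequality. *SIAM J. Discrete Math.*, 2014.
- [KKMO07] S. Khot, G. Kindler, E. Mossel, R. O'Donnell. Optimal inapproximability results for MAX-CUT and other 2-variable CSPs? *SIAM J. Comput.*, 2007.
- [KL26] P. Kothari, A. Lin. Exponential lower bounds on semidefinite programming relaxations for CSPs. arXiv:2612.02300, 2026.
- [KMOW17] P. Kothari, R. Mori, R. O'Donnell, D. Witmer. Sum of squares lower bounds for refuting any CSP. STOC 2017.
- [KO09] S. Khot, R. O'Donnell. SDP gaps and UGC-hardness for Max-Cut-Gain. *Theory of Computing*, 2009.
- [LRS15] J. Lee, P. Raghavendra, D. Steurer. Lower bounds on the size of semidefinite programming relaxations. STOC 2015.
- [MRX20] S. Mohanty, P. Raghavendra, J. Xu. Lifting sum-of-squares lower bounds: degree-2 to degree-4. STOC 2020.
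- [Ope26] OpenAI. The Unique Games Theorem. Preprint, github.com/openai/math, 2026.
- [OW08] R. O'Donnell, Y. Wu. An optimal SDP algorithm for Max-Cut, and equally optimal Long Code tests. STOC 2008.
- [Sch08] G. Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. FOCS 2008.
- [TSSW00] L. Trevisan, G. Sorkin, M. Sudan, D. Williamson. Gadgets, approximation, and linear programming. *SIAM J. Comput.*, 2000.
- [Tul09] M. Tulsiani. CSP gaps and reductions in the Lasserre hierarchy. STOC 2009.

## A From SoS degree to SDP size

Let $T_\rho$ be the noise operator on the hypercube. We use the following case of [KL26, Theorem 1.10].

**Fact A.1.** Let $F:\{\pm1\}^n\to[0,1]$, $\rho\in(0,1)$, $\varepsilon_0\in(0,1]$ and $8\le d\le n$. Suppose a degree-$d$ pseudoexpectation with density $P$ has $\tilde{\mathbb E}[T_\rho F]<-\varepsilon_0$. Put $p=\lceil d/4\rceil$. For $N\ge2n$, consider the matrix $(S,x)\mapsto F(x_S)$ indexed by $\binom{[N]}n\times\{\pm1\}^N$. Its psd rank is at least
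$$\Big(\frac{Nd\log(1/\rho)}{Cnp\log^2p}\Big)^{p/2}\frac{\varepsilon_0}{2\|P\|_\infty},$$
where $C$ is an absolute constant.

*Proof of Corollary 1.5.* Take a gap instance $G$ on $n$ vertices, with a pseudoexpectation of even degree $d=\Omega(n)$. By Theorem 1.2, such instances exist for all large multiples $n$ of a constant.

Represent the pseudoexpectation by a density $P$ of degree at most $d$. Its Fourier coefficients are pseudomoments, which lie in $[-1,1]$. Hence $\|P\|_\infty\le2^n$.

The function $F=c'-\mathrm{cut}_G$ takes values in $[0,1]$, and
$$\tilde{\mathbb E}[T_\rho F]\le c'-\tfrac12-\rho^2\big(c-\tfrac12\big).$$
This is a negative constant for a fixed $\rho$ close enough to $1$.

Take $n\sim\alpha N/\log^2N$, where $\alpha$ is a small enough constant. Fact A.1 then gives psd rank at least $2^n$. The rows of the matrix are the slack functions $c'-\mathrm{cut}$ of copies of $G$ inside $[N]$, and each copy has maximum cut at most $s$. By [LRS15, Proposition 6.1], this psd rank is a lower bound on the size of any relaxation as in the corollary. ∎
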